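\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\spinc}{spin$^c$ }
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}

\title[An instanton obstruction to positive scalar curvature]{An Instanton Obstruction to Positive Scalar Curvature Beyond the Bauer-Furuta Invariant}
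\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known obstructions to positive scalar curvature on a closed, simply connected, non-spin 4-manifold come from the Seiberg-Witten equations, and the strongest of them is the Bauer-Furuta invariant. We give an obstruction from Yang-Mills theory and prove that it applies to manifolds which the Seiberg-Witten equations cannot obstruct. The obstruction is the index of the Dirac operator coupled to two $SO(3)$-instantons whose Stiefel-Whitney classes add up to that of the manifold. We obtain infinitely many simply connected non-spin 4-manifolds which admit no metric of non-negative scalar curvature, although their Bauer-Furuta invariants vanish for every \spinc structure and both orientations. The smallest is the sum of two $K3$ surfaces along $\RP^3$.
\end{abstract}

\maketitle

\section{Introduction}

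A closed, simply connected manifold of dimension at least five which is not spin always has a metric of positive scalar curvature \cite{GL}. In dimension four this fails. Witten \cite{Witten} observed that positive scalar curvature rules out irreducible solutions of the Seiberg-Witten equations, so a 4-manifold with $b^+>1$ and a non-zero Seiberg-Witten invariant has no such metric. The same argument applies to the stable cohomotopy refinement of Bauer and Furuta \cite{BF1}.

The refinement reaches further because it can survive gluing. Bauer \cite{BF2} proved that the invariant of a connected sum is the smash product of the invariants of the summands, and Ishida-LeBrun \cite{IL} used this to calculate Yamabe invariants of connected sums of up to four complex surfaces. Tomlin \cite{Tomlin} extended Bauer's formula to families, and pointed out that the 3-sphere in the neck may be replaced by any spherical 3-manifold.

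As far as we know, every obstruction found so far for simply connected non-spin 4-manifolds has come from the Seiberg-Witten equations. The theorem of Lichnerowicz \cite{Lich} needs a spin structure, and the minimal hypersurface method \cite{SY} needs a non-trivial fundamental group. One is led to ask whether the Bauer-Furuta invariant is a complete obstruction for this class of manifolds. In this paper we show that it is not.

Let $E(n)$ be the simply connected elliptic surface with Euler characteristic $12n$ and no multiple fibres. It contains spheres of square $-2$, and we fix one in Section \ref{S:Elliptic}. A tubular neighbourhood of this sphere is bounded by $\RP^3$, which has an orientation reversing isometry. Removing such neighbourhoods from $E(m)$ and $E(n)$ and identifying the boundaries gives a closed oriented manifold $E(m)\#_{\RP^3}E(n)$. The case $m=n=2$ was proposed by Stern \cite{Stern} as a test for methods that go beyond the Seiberg-Witten invariant.

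\begin{theorem}\label{T:Main}
Let $m,n\geq 2$ be even and let $Z=E(m)\#_{\RP^3}E(n)$. Then $Z$ is simply connected and non-spin, and it is homeomorphic to
\[
(2m+2n-2)\,\CP^2\,\#\,(10m+10n-4)\,\overline{\CP}{}^2 .
\]
It has the following properties.
\begin{enumerate}
\item For each orientation and each \spinc structure, there is a metric and a perturbation for which the Seiberg-Witten equations have no solutions. In particular, all Bauer-Furuta invariants of $Z$ vanish.
\item $Z$ admits no metric of non-negative scalar curvature.
\item The Yamabe invariant of $Z$ is zero.
\end{enumerate}
\end{theorem}

The obstruction behind (2) is simple to state. For a metric $g$ on $X$ and a class $w\in H^2(X;\Z_2)$, let $\kappa_g(w)$ be the least value of $-\frac14p_1(P)$ among $SO(3)$-bundles $P$ with $w_2(P)=w$ that carry a $g$-anti-self-dual connection. Set $\kappa_g(w)=\infty$ if there is no such bundle.

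\begin{theorem}\label{T:Obstruction}
Let $X$ be a closed, oriented, simply connected 4-manifold and let $g$ be a metric with scalar curvature $s\geq0$. Assume that $s$ is not identically zero or that $b^+(X)>3$. Then every $w\in H^2(X;\Z_2)$ satisfies
\begin{equation}\label{E:Obstruction}
\kappa_g(w)+\kappa_g(w+w_2(X))\geq-\frac{\sigma(X)}{4}.
\end{equation}
\end{theorem}

When $X$ is spin and $w=0$, the left side is zero and we recover the obstruction of Lichnerowicz. When $X$ is not spin, a pair of instantons takes over the role of the spin structure. The difficulty is to show that two suitable instantons exist for \emph{every} metric on $Z$. The usual Donaldson invariants cannot do this because $b^+(Z)$ is even. We stretch the $\RP^3$ neck instead and find that, for two classes which differ by $w_2(Z)$, the moduli space consists of an odd number of circles. The index bundle gives each circle its non-bounding spin structure, so no change of metric can remove them all.

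Several ingredients have earlier sources. The vanishing theorem for spinors coupled to an instanton goes back to Atiyah-Hitchin-Singer \cite{AHS}, and Pidstrigach-Tyurin \cite{PT} used the coupled Dirac operator to define invariants. Torsion instanton invariants for even $b^+$ were introduced by Fintushel-Stern \cite{FS2} and developed in \cite{AMR,SasSO3}, and Sasahira \cite{SasLens} proved a gluing formula for them along lens spaces. Those invariants evaluate a degree one cohomology class on the moduli space. They cannot detect our circles, which are null-homotopic in the space of connections. Our count is modelled on the appearance of the Hopf map in Bauer's formula \cite{BF2} and on its description by spin bordism in \cite{SasSpin}. The metrics used for (1) and (3) are adapted from LeBrun \cite{LeBrun}.

\section{Instantons and scalar curvature}\label{S:Obstruction}

All 4-manifolds are smooth, connected and oriented. An instanton is an anti-self-dual connection on an $SO(3)$-bundle, and we identify such a bundle $P$ with its adjoint bundle $\ad P$. The charge of $P$ over a closed manifold $X$ is $\kappa(P)=-\frac14p_1(P)[X]$. The charge of an instanton is non-negative and is zero only if the instanton is flat. If $X$ is simply connected, then $P$ is determined by $w_2(P)$ and $\kappa(P)$, and the charges of bundles with the same $w_2$ differ by integers \cite{DW}.

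\begin{proof}[Proof of Theorem \ref{T:Obstruction}]
Suppose that $A$ and $A'$ are instantons on bundles $P$ and $P'$ of charges $\kappa$ and $\kappa'$, where $w_2(P)+w_2(P')=w_2(X)$ and $\kappa+\kappa'<-\sigma(X)/4$. Lift $P$ and $P'$ to $U(2)$-bundles $E$ and $E'$. The class $c=-c_1(E)-c_1(E')$ reduces to $w_2(X)$, so there is a \spinc structure with determinant line $(\det E\otimes\det E')^{-1}$. Let $\bS^\pm$ be its spinor bundles.

Choose connections on $\det E$ and $\det E'$. Together with $A$, $A'$ and the Levi-Civita connection, these determine a connection on $\bS^\pm\otimes E\otimes E'$. The central parts of the three curvatures cancel, so the twisting curvature is $F_A\otimes1+1\otimes F_{A'}$. This is anti-self-dual and therefore acts trivially on positive spinors. The Weitzenb\"ock formula for the coupled Dirac operator $\mathcal D$ on $\bS^+\otimes E\otimes E'$ is thus
\begin{equation}\label{E:Weitz}
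\mathcal D^*\mathcal D=\nabla^*\nabla+\frac s4 .
\end{equation}
We have $e^{-c_1(E)/2}\ch(E)=2+\frac14p_1(P)$, and similarly for $E'$. The index theorem gives
\begin{align*}
\ind\mathcal D&=\int_X\Big(2+\frac{p_1(P)}4\Big)\Big(2+\frac{p_1(P')}4\Big)\Big(1-\frac{p_1(X)}{24}\Big)\\
&=-\frac{\sigma(X)}2-2(\kappa+\kappa'),
\end{align*}
which is positive. Hence $\mathcal D\phi=0$ for some $\phi\neq0$. By (\ref{E:Weitz}), $\phi$ is parallel and $s$ is identically zero.

It remains to show that $b^+(X)\leq3$. Since $\phi$ is parallel, it is annihilated by the curvature of $\bS^+\otimes E\otimes E'$. Evaluate this curvature on a self-dual bivector $\omega$. The twisting curvature contributes nothing, and what remains is a non-zero multiple of $W^+(\omega)\in\Lambda^+\cong\mathfrak{su}(\bS^+)$ acting on the first factor. Non-zero elements of $\mathfrak{su}(2)$ are invertible, so the self-dual Weyl tensor $W^+$ vanishes. When $s=0$ and $W^+=0$, the Weitzenb\"ock formula for 2-forms shows that self-dual harmonic forms are parallel. Thus $b^+(X)\leq3$, contrary to the hypothesis.
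\end{proof}

\section{One-dimensional moduli spaces}\label{S:Circles}

Let $X$ be closed and simply connected with $b^+(X)\equiv2\bmod4$. Fix a bundle $P\to X$ with
\begin{equation}\label{E:Charge}
w_2(P)=w\neq0,\qquad\kappa(P)=\frac{3b^+(X)+4}{8}.
\end{equation}
Note that $p=p_1(P)[X]=-\frac12(3b^+(X)+4)$ is odd. For a connection $A$ and a metric $g$, the deformation operator
\[
D_A=d_A^*\oplus d_A^+:\Omega^1(\ad P)\to\Omega^0(\ad P)\oplus\Omega^2_+(\ad P)
\]
has index $8\kappa(P)-3(1+b^+(X))=1$. Let $\Bcal$ be the space of irreducible connections modulo the automorphism group of $P$, which acts freely. Let $\Rcal$ be the contractible space of metrics. A map from a compact space $\Sigma$ to $\Bcal\times\Rcal$ determines an $SO(3)$-bundle $\bP\to X\times\Sigma$ and an index class $\ind D\in KO(\Sigma)$.

\subsection{The index bundle}

\begin{lemma}\label{L:w2}
If $\Sigma$ is a circle, then $w_1(\ind D)=0$. If $\Sigma$ is a closed oriented surface, then $w_2(\ind D)=0$.
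\end{lemma}

\begin{proof}
Let $\beta\to\Sigma$ be the restriction of $\bP$ to a point of $X$. Form $X'=X\#\CP^2$ at this point, and extend $\bP$ to $\bP'\to X'\times\Sigma$ by pulling back $\beta$ over the new summand. For the pullback of $\beta$ to $S^4\times\Sigma$ and $\CP^2\times\Sigma$, the index classes are $-\beta$ and $-2\beta$. Excision for the real families index \cite{AS} therefore gives
\begin{equation}\label{E:Excision}
\ind D_X=\ind D_{X'}+\beta .
\end{equation}
The manifold $X'$ is simply connected with odd $b^+$, so it has an almost complex structure. The symbol of $D_{X'}$ is then homotopic to that of $\bar\partial^*\oplus\bar\partial$ on $(0,1)$-forms with values in $\ad\bP'\otimes\C$. Hence $\ind D_{X'}$ underlies a complex class $J$. Both $J$ and $\beta$ are orientable, which proves the first claim.

Now let $\Sigma$ be a closed oriented surface, which we may take to be connected. The index theorem for families gives
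\[
c_1(J)[\Sigma]=-\tfrac12\,\langle p_1(\bP')\,c_1(X'),[X'\times\Sigma]\rangle .
\]
Since $H^1(X';\Z_2)=0$, the class $w_2(\bP')$ has an integral lift $v+bx$. Here $v\in H^2(X';\Z)$ lifts $w$, the class $x$ generates $H^2(\Sigma;\Z)$, and $b\equiv w_2(\beta)[\Sigma]\bmod2$. We have $p_1(\bP')\equiv(v+bx)^2\bm{}\pmod4$, so
\[
c_1(J)[\Sigma]\equiv b\,(v\cdot c_1(X'))\equiv b\,v^2\equiv bp\pmod2 .
\]
By (\ref{E:Excision}), $w_2(\ind D_X)[\Sigma]=b(p+1)$. This vanishes because $p$ is odd.
\end{proof}

We also need a relative version of $w_2(\ind D)$. Let $\Sigma$ be a compact orientable surface mapping to $\Bcal\times\Rcal$ such that $D$ is surjective at all points of $\partial\Sigma$. Choose a bundle map $\iota$ from a trivial bundle $\Sigma\times V$ to the target of $D$ such that $D\oplus\iota$ is surjective everywhere, with $3\leq\dim V<\infty$. Then $K=\ker(D\oplus\iota)$ is a vector bundle, and it is orientable by Lemma \ref{L:w2}. Over $\partial\Sigma$ there is an exact sequence
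\[
0\to\ker D\to K\to V\to0,
\]
in which $\ker D$ is an orientable line bundle. This trivialises $K$ over each boundary circle, uniquely up to homotopy and a constant change of basis.

\begin{definition}
Cap off the boundary circles of $\Sigma$ with disks and extend $K$ over them using these trivialisations. We write $\nu(\Sigma)\in\Z_2$ for the second Stiefel-Whitney number of the resulting bundle.
\end{definition}

Equivalently, $\nu(\Sigma)$ is the obstruction to extending the boundary trivialisation over $\Sigma$, once the bases are chosen to agree with an orientation of $K$. Enlarging $V$ adds a trivial summand to $K$, so $\nu$ does not depend on $\iota$. It is additive when surfaces are glued along boundary circles, and it is zero if $D$ is surjective over all of $\Sigma$. By Lemma \ref{L:w2}, it is also zero if $\Sigma$ is closed.

\subsection{An existence criterion}

Call a metric $g$ \emph{admissible} for $P$ if $\kappa_g(w)\geq\kappa(P)$ and $D_A$ is surjective for every $g$-instanton $A$ on $P$. These instantons are then irreducible. By Uhlenbeck's theorem, their moduli space $M(g)\subset\Bcal$ is a compact 1-manifold.

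\begin{proposition}\label{P:Criterion}
Let $g_0$ be an admissible metric. Suppose that $M(g_0)$ has an odd number of components, and that each component bounds a disk $\Delta\to\Bcal\times\{g_0\}$ with $\nu(\Delta)=0$. Then $\kappa_g(w)\leq\kappa(P)$ for every metric $g$.
\end{proposition}

\begin{proof}
Suppose that $\kappa_{g_1}(w)>\kappa(P)$. Then $g_1$ is admissible and $M(g_1)$ is empty. Join $g_0$ to $g_1$ by a generic path $g_t$. There are no flat connections with $w_2=w$, and reducible instantons are avoided because $b^+(X)\geq2$. The parameterised moduli spaces are cut out transversely \cite[Section 4.3]{DK}. Those of charge less than $\kappa(P)$ have dimension at most $-6$, so they are empty. Hence the parameterised moduli space $\Mcal$ for $P$ is a compact surface with boundary $M(g_0)$.

Let $\widetilde D$ be the linearisation of the parameterised equation. It is obtained from $D$ by adding one real variable, the variation of $t$. It is surjective with kernel $T\Mcal$. Choose $\iota$ over $\Mcal$ as above and set $\widetilde K=\ker(\widetilde D\oplus\iota)$. There are exact sequences
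\[
0\to K\to\widetilde K\to\R\to0,\qquad0\to T\Mcal\to\widetilde K\to V\to0 .
\]
In particular $\Mcal$ is orientable. Over $\partial\Mcal$, the line bundle $\ker D=T\partial\Mcal$ is contained in $\widetilde K$ with quotient $\R\oplus V$. It follows that the boundary trivialisation of $K\oplus\R$ agrees with the trivialisation of $T\Mcal\oplus V$ given by a vector tangent to $\partial\Mcal$, a vector transverse to it and a basis of $V$. By the Poincar\'e-Hopf theorem, $\nu(\Mcal)\equiv\chi(\Mcal)\bmod2$.

The Euler characteristic of a compact orientable surface has the same parity as its number of boundary circles, so $\nu(\Mcal)=1$. Attaching the disks $\Delta$ to $\Mcal$ gives a closed orientable surface with $\nu=1$. This contradicts Lemma \ref{L:w2}.
\end{proof}

\subsection{Sums along $\RP^3$}

Let $Y=\RP^3$ with its round metric. Let $N$ be the disk bundle over $S^2$ with Euler number $-2$. We regard $N$ as the resolution of the unit ball in $\C^2/\pm1$, so that $\partial N=Y$.

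\begin{definition}\label{D:Triple}
An \emph{odd triple} $(X,S,\ell)$ consists of the following data.
\begin{enumerate}
\item A closed, simply connected 4-manifold $X$ with $b^+(X)\equiv3\bmod4$.
\item An embedded sphere $S\subset X$ of square $-2$ with simply connected complement.
\item A class $\ell\in H^2(X;\Z)$ with $\ell\cdot S=1$ and $\ell^2=-\frac32(1+b^+(X))$.
\end{enumerate}
The bundle with $w_2=\ell\bmod2$ and $p_1=\ell^2$ has a zero-dimensional moduli space of instantons. We require that its Donaldson invariant $q(X,\ell)$, the signed number of points in this moduli space, is odd.
\end{definition}

Given two odd triples $(X_j,S_j,\ell_j)$, let $W_j$ be the complement of an open tubular neighbourhood of $S_j$. Define
\[
Z=X_1\#_YX_2=W_1\cup_YW_2
\]
using an orientation reversing isometry of $Y$. Any two such isometries are isotopic. The manifold $Z$ is simply connected and
\begin{equation}\label{E:Invariants}
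b^+(Z)=b^+(X_1)+b^+(X_2),\qquad\sigma(Z)=\sigma(X_1)+\sigma(X_2)+2 .
\end{equation}
In particular $b^+(Z)\equiv2\bmod4$.

Let $\delta\in H^2(Z;\Z_2)$ be the Mayer-Vietoris coboundary of the generator of $H^1(Y;\Z_2)$. Since each $W_j$ is simply connected, $\delta$ is the unique non-zero class that vanishes on both $W_1$ and $W_2$. Both $\ell_1$ and $\ell_2$ restrict to the generator of $H^2(Y;\Z_2)$. Hence exactly two classes in $H^2(Z;\Z_2)$ restrict to $\ell_j\bmod2$ on each $W_j$, and they differ by $\delta$.

\begin{theorem}[Existence Theorem]\label{T:Existence}
Let $Z=X_1\#_YX_2$ be the sum of two odd triples, and let $w$ be either of the two classes that restrict to $\ell_j\bmod2$ on each $W_j$. Then every metric $g$ on $Z$ satisfies
\[
\kappa_g(w)\leq\frac{3b^+(Z)+4}{8}.
\]
\end{theorem}

\section{Instantons on the neck}\label{S:Neck}

The proof of Theorem \ref{T:Existence} uses the standard analysis of instantons on manifolds with cylindrical ends, in the case of a non-degenerate flat limit. We state what we need from \cite[Chapters 3--5]{FloerYM}; see also \cite{MMR}. Equivalently, one may view the ends as orbifold points and use the equivariant form of \cite[Section 7.2]{DK}.

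\subsection{Cylindrical ends}

Let $\Lambda\to Y$ be the flat complex line bundle with holonomy $-1$, and let $\rho$ be the induced connection on $Q=\R\oplus\Lambda$. This is the only flat $SO(3)$-connection on $Y$ with $w_2\neq0$. We have $H^0(Y;\ad\rho)=\R$ and $H^1(Y;\ad\rho)=0$. The stabiliser of $\rho$ is $\Gamma=O(2)$, and its identity component $\Gamma_0=S^1$ acts by scalars on $\Lambda$.

Let $W$ be a compact, simply connected 4-manifold bounded by $Y$, with either orientation. Let $\widehat W=W\cup([0,\infty)\times Y)$, with the product metric on the end. \emph{All bundles over $\widehat W$ are assumed to have $w_2\neq0$ on $Y$, and all instantons are assumed to have finite energy.} No such instanton is flat, and each converges exponentially to $\rho$. A \emph{framing} of a connection is an identification of the bundle over the end with $Q$ under which this convergence holds. The group $\Gamma$ acts on framings. The charge $\kappa(A)$ is defined by the Chern-Weil integral.

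Fix a small $\alpha>0$. Let $D_A^+$ and $D_A^-$ denote the operator $D_A$ from $L^2_1$ to $L^2$ with weights $e^{\alpha t}$ and $e^{-\alpha t}$ respectively. Thus $D_A^+$ acts on decaying sections. Both operators are Fredholm, and we write
\[
d(A)=\ind D_A^+=\ind D_A^--1 .
\]
For an instanton $A$, the cokernel of $D_A^+$ is $H^0_A\oplus H^2_A$. Here $H^0_A$ is the Lie algebra of the stabiliser and $H^2_A$ is the space of self-dual $L^2$-forms with $d_A\omega=0$. Call $A$ \emph{regular} if $H^2_A=0$, and \emph{rigid} if also $\ker D_A^+=0$. If $A$ is rigid and irreducible, then $D_A^+$ is invertible and $D_A^-$ is surjective with a one-dimensional kernel.

\begin{lemma}\label{L:Index}
The index is given by $d(A)=8\kappa(A)-3b^+(W)-2$.
\end{lemma}

\begin{proof}
The Atiyah-Patodi-Singer theorem gives $d(A)=8\kappa(A)-3(1+b^+(W))+c$, where $c$ depends only on $\rho$ and the orientation of $Y$. An orientation reversing isometry of $Y$ preserves $\rho$, so $c$ is the same for both orientations. If two connections are glued to give a connection on a closed manifold, then its index is
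\[
\ind D^+_{A_1}+\ind D^-_{A_2}=d(A_1)+d(A_2)+1 .
\]
Comparison with the index formula $8\kappa-3(1+b^+)$ for the closed manifold gives $c=1$.
\end{proof}

We use the generic metrics theorem \cite{FU}, \cite[Section 4.3]{DK}, varying the metric only on a compact set. For a generic metric on $\widehat W$, all irreducible instantons are regular and so have $d\geq0$. If $b^+(W)>0$, then there are no reducible instantons. Reducibles cannot be avoided on $\widehat N$, and we need the following description of them.

\begin{lemma}\label{L:DiskBundle}
There is a metric on $\widehat N$ for which every instanton has $d\geq-1$, with equality for exactly one gauge equivalence class. This instanton is rigid and has stabiliser $\Gamma_0$.
\end{lemma}

\begin{proof}
Since $N$ is simply connected and negative definite, the reducible instantons correspond to line bundles of odd degree $\pm j$ on the zero section. They have charge $j^2/8$, stabiliser $\Gamma_0$ and index $j^2-2$. Let $A$ be the one with $j=1$. If $A$ is regular then it is rigid, because $d(A)=-1$ and $H^0_A=\R$.

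The Eguchi-Hanson metric has $s=0$ and $W^+=0$. For this metric, the Weitzenb\"ock formula shows that elements of $H^2_A$ are parallel, hence zero. The space $H^2_A$ is conformally invariant, and the Eguchi-Hanson metric is conformal to one that converges exponentially to the product metric on the end. Regularity of $A$ is an open condition. It therefore persists when we make the metric exactly cylindrical far along the end and then perturb it to be generic.
\end{proof}

\subsection{Stretching the neck}

Let $X=W_1\cup_YW_2$, with $W_1$ and $W_2$ as above. Metrics on $\widehat W_1$ and $\widehat W_2$ give a metric $g_T$ on $X$ with a neck of length $2T$. Given framed connections $A_j$ on $\widehat W_j$ and $\gamma\in\Gamma$, cut off each $A_j$ so that it equals $\rho$ in the middle of the neck, and identify the two bundles there by $\gamma$. Denote the result by $A_1\#_\gamma A_2$. We omit $\gamma$ when it is the identity.

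\begin{theorem}[\cite{FloerYM} Sections 3.3, 4.4 and 5.1]\label{T:Gluing}
The following statements hold.
\begin{enumerate}
\item Let $T_i\to\infty$, and let $B_i$ be $g_{T_i}$-instantons on a fixed bundle $P$ with $w_2(P)|_Y\neq0$. Up to gauge, a subsequence converges away from finitely many points to instantons $A_j$ on $\widehat W_j$. Their bundles have Stiefel-Whitney classes $w_2(P)|_{W_j}$, and $\kappa(A_1)+\kappa(A_2)\leq\kappa(P)$.

\item Let $A_1$ and $A_2$ be framed rigid instantons, with $A_1$ irreducible. For large $T$ there is a continuous family of irreducible, regular $g_T$-instantons
\[
A_1\#_\gamma A_2+a_\gamma,\qquad\gamma\in\Gamma,
\]
where $\sup|a_\gamma|\to0$ as $T\to\infty$. This family induces an embedding of $\Gamma/\mathrm{Stab}(A_2)$ in the space of gauge equivalence classes. Inequivalent pairs $(A_1,A_2)$ have disjoint images. If the limit in (1) is $(A_1,A_2)$ and no charge is lost, then $B_i$ lies in the image for large $i$.

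\item Let $A_z$ be a compact family of framed connections on $\widehat W_1$ with uniform exponential decay, and let $A_2$ be a framed connection on $\widehat W_2$ with $D^-_{A_2}$ surjective. Let $\iota$ be the inclusion of a finite dimensional space $V$ of compactly supported sections such that $D^+_{A_z}\oplus\iota$ is surjective for all $z$. Then $D_{A_z\#A_2}\oplus\iota$ is surjective for large $T$, and it remains so if the connection is changed by a $C^0$-small amount independent of $T$. There is an isomorphism of vector bundles
\[
\ker(D^+_{A_z}\oplus\iota)\oplus\ker D^-_{A_2}\longrightarrow\ker(D_{A_z\#A_2}\oplus\iota)
\]
under which the two projections to $V$ agree up to an error that tends to zero as $T\to\infty$.
\end{enumerate}
\end{theorem}

Part (3) is the linear gluing theorem for norms weighted by $e^{\alpha t}$ along the whole neck. This weight makes the operator on the cylinder invertible, and it does not affect kernels or cokernels on the closed manifold.

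By Lemma \ref{L:Index}, the limit in (1) satisfies
\begin{equation}\label{E:Count}
d(A_1)+d(A_2)+1\leq8\kappa(P)-3(1+b^+(X)),
\end{equation}
with equality exactly when no charge is lost.

\begin{lemma}\label{L:TwoComponents}
The two components of $\Gamma$ give bundles over $X$ whose Stiefel-Whitney classes differ by the coboundary of the generator of $H^1(Y;\Z_2)$. Hence each of the two classes with the given restrictions to $W_1$ and $W_2$ arises from exactly one component.
\end{lemma}

\begin{proof}
An automorphism $h$ of $Q$ is a section of a bundle of groups with fibre $SO(3)$. The obstruction to lifting $h$ to the associated bundle with fibre $SU(2)$ lies in $H^1(Y;\Z_2)$. Changing the identification by $h$ changes $w_2$ by the coboundary of this obstruction. Regard $SU(2)$ as the unit quaternions, so that the holonomy of $\rho$ lifts to $i$. The lifts of elements of $\Gamma_0$ commute with $i$, and the lifts of elements of $\Gamma\setminus\Gamma_0$ anticommute with $i$. The obstruction is therefore zero on $\Gamma_0$ and non-zero on the other component.
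\end{proof}

\subsection{Counting instantons on a summand}

Let $(X,S,\ell)$ be an odd triple and write $X=W\cup_YN$. Fix a generic metric on $\widehat W$. Let $M(W)$ be the set of gauge equivalence classes of instantons on $\widehat W$ with $w_2=\ell|_W\bmod2$ and $d=0$. They are irreducible and rigid.

\begin{proposition}\label{P:OddCount}
The set $M(W)$ is finite and has an odd number of elements.
\end{proposition}

\begin{proof}
A sequence in $M(W)$ has a subsequence that converges away from finitely many points. The limit has $d\geq0$, so no charge is lost by Lemma \ref{L:Index}. Thus $M(W)$ is compact. It is discrete by rigidity, hence finite.

Give $\widehat N$ the metric of Lemma \ref{L:DiskBundle} and stretch the neck of $X$. The right side of (\ref{E:Count}) is zero for the bundle in Definition \ref{D:Triple}, and it is negative for bundles of smaller charge. The left side is always non-negative. For large $T$ there are therefore no instantons of smaller charge. Moreover, every limit of instantons on the given bundle consists of a point of $M(W)$ and the rigid reducible on $\widehat N$, with no loss of charge.

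By Theorem \ref{T:Gluing}(2), each point of $M(W)$ gives two regular instantons, indexed by $\Gamma/\Gamma_0$. By Lemma \ref{L:TwoComponents}, exactly one of them has $w_2=\ell\bmod2$. So the moduli space that defines $q(X,\ell)$ is in bijection with $M(W)$.
\end{proof}

\section{Proof of the Existence Theorem}\label{S:Proof}

Let $Z$ and $w$ be as in Theorem \ref{T:Existence}, and fix generic metrics on $\widehat W_1$ and $\widehat W_2$. Gluing a point of $M(W_1)$ to a point of $M(W_2)$ gives a bundle $P\to Z$ with $w_2(P)=w$ whose deformation operator has index one. Thus $P$ satisfies (\ref{E:Charge}). We verify the hypotheses of Proposition \ref{P:Criterion} for $g_T$ with $T$ large.

\subsection{The circles}

\begin{lemma}\label{L:Circles}
For large $T$, the metric $g_T$ is admissible and $M(g_T)$ has one component for each pair $([A_1],[A_2])\in M(W_1)\times M(W_2)$. In particular, the number of components is odd.
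\end{lemma}

\begin{proof}
The left side of (\ref{E:Count}) is at least one, since $d(A_1)$ and $d(A_2)$ are non-negative. The right side equals one for $P$, and is at most $-7$ for bundles with the same $w_2$ and smaller charge. Hence those bundles carry no instantons for large $T$. Every limit of instantons on $P$ lies in $M(W_1)\times M(W_2)$, with no loss of charge.

By Theorem \ref{T:Gluing}(2), each pair gives a copy of $\Gamma$ consisting of irreducible, regular instantons, and these account for all instantons on $P$. By Lemma \ref{L:TwoComponents}, exactly one of the two circles of $\Gamma$ belongs to $P$. The last claim follows from Proposition \ref{P:OddCount}.
\end{proof}

\subsection{The disks}

Fix a pair $(A_1,A_2)$. We contract the corresponding circle by deforming $A_1$ to a reducible connection. Let $L\to\widehat W_1$ be the line bundle with first Chern class $\ell_1|_{W_1}$. Since $\ell_1\cdot S_1$ is odd, $L$ has a unitary connection that agrees with $\Lambda$ over the end. Let $A_0$ be the induced framed connection on $\R\oplus L$. It need not be an instanton.

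The restriction of $\ell_1$ to the neighbourhood of $S_1$ has square $-\frac12$. Hence
\[
8\kappa(A_0)=-2\big(\ell_1^2+\tfrac12\big)=3b^+(W_1)+2 .
\]
By Lemma \ref{L:Index}, $d(A_0)=0$ and $\kappa(A_0)=\kappa(A_1)$.

\begin{lemma}\label{L:Reduction}
For a suitable framing of $A_1$, the bundle carrying $A_1$ is isomorphic to $\R\oplus L$ by an isomorphism that respects the framings.
\end{lemma}

\begin{proof}
The two bundles have the same $w_2$ and $H^4(W_1;\Z)=0$, so they are isomorphic \cite{DW}. Over the end, an isomorphism is described by an automorphism $h$ of $Q$. As in the proof of Lemma \ref{L:TwoComponents}, after changing the framing of $A_1$ by an element of $\Gamma$ we may assume that $h$ lifts to the bundle with fibre $SU(2)$. Sections of this bundle over $Y$ are classified up to homotopy by their degree. Up to sign, the degree of $h$ is $\kappa(A_1)-\kappa(A_0)=0$. So $h$ is homotopic to the identity, and the isomorphism can be corrected along the end.
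\end{proof}

From now on we regard $A_1$ as a connection on $\R\oplus L$. Choose the framing of $A_2$ so that our circle in $M(g_T)$ corresponds to $\Gamma_0$. Let $u_\theta$ be the gauge transformation of $\R\oplus L$ that multiplies $L$ by $e^{i\theta}$. It fixes $A_0$, and over the end it equals $e^{i\theta}\in\Gamma_0$. For $z=re^{i\theta}$ in the closed unit disk, define
\[
A_r=(1-r)A_0+rA_1,\qquad A_z=u_\theta(A_r).
\]
This family is continuous at $z=0$ because $u_\theta$ fixes $A_0$.

As $z$ goes once around the unit circle, $A_z\#A_2$ is gauge equivalent to $A_1\#_\gamma A_2$ with $\gamma$ going once around $\Gamma_0$. Extend the family $A_z\#A_2$ over an outer annulus by linear paths to the exact solutions in Theorem \ref{T:Gluing}(2). All of these connections are irreducible for large $T$. Indeed, the holonomies of $A_2$ around some finite set of loops have no common invariant line, and this condition is $C^0$-open. We obtain a disk $\Delta\to\Bcal$ whose boundary is the given component of $M(g_T)$.

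\begin{proposition}\label{P:Disk}
For large $T$ we have $\nu(\Delta)=0$.
\end{proposition}

\begin{proof}
When $|z|=1$, the operator $D^+_{A_z}$ is invertible. By Theorem \ref{T:Gluing}(3) with $V=0$, the operator $D$ is surjective over the outer annulus. So the annulus does not contribute to $\nu(\Delta)$, and it suffices to consider the family $A_z\#A_2$ over the unit disk.

Choose a finite dimensional space $V$ of compactly supported sections over $\widehat W_1$ such that $D^+_{A_r}\oplus\iota$ is surjective for all $r\in[0,1]$. The circle $u_\theta$ acts on sections with weights zero and one, so the span of all translates of $V$ is still finite dimensional. We may therefore assume that $V$ is invariant and that $\dim V\geq3$. Then $D^+_{A_z}\oplus\iota$ is surjective for all $z$, and its kernel satisfies $K_z=u_\theta K_r$. For $|z|=1$, the projection $\pi_z:K_z\to V$ is an isomorphism and $\pi_z=u_\theta\pi_1u_\theta^{-1}$.

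By Theorem \ref{T:Gluing}(3), the kernel bundle for the family on $Z$ is isomorphic to $K_z\oplus\ker D^-_{A_2}$, where the second summand is a fixed line. For large $T$, its boundary trivialisation is homotopic to $\pi_z\oplus\mathrm{id}$. Thus $\nu(\Delta)$ is the obstruction to extending the trivialisation $\pi_z$ of $K_z$ over the disk.

Choose a continuous family of isomorphisms $\varphi_r:K_0\to K_r$ with $\varphi_0=\mathrm{id}$. Then $u_\theta\varphi_ru_\theta^{-1}$ trivialises $K_z$ over the whole disk. Comparing this with $\pi_z$ on the boundary gives the loop of isomorphisms
\[
\theta\longmapsto u_\theta\,(\pi_1\varphi_1)\,u_\theta^{-1}:K_0\to V .
\]
Its class in $\pi_1(GL(V))=\Z_2$ is the sum of the classes of the circle actions on $K_0$ and $V$. Each action contributes the complex dimension of its weight one part. Therefore $\nu(\Delta)$ is the parity of the complex index $k$ of the summand of $D^+_{A_0}$ that acts on $L$-valued forms.

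The other summand of $D^+_{A_0}$ is $d^*\oplus d^+$ acting on decaying real forms. It has index $-(1+b^+(W_1))$. Since $d(A_0)=0$, we find that
\[
k=\frac{1+b^+(W_1)}{2}.
\]
This is even because $b^+(W_1)=b^+(X_1)\equiv3\bmod4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Existence}]
By Lemma \ref{L:Circles} and Proposition \ref{P:Disk}, the metric $g_T$ satisfies the hypotheses of Proposition \ref{P:Criterion} for large $T$.
\end{proof}

\section{Scalar curvature of sums along $\RP^3$}\label{S:Elliptic}

The two classes in Theorem \ref{T:Existence} differ by $\delta$. When the summands are spin, this is exactly the difference that Theorem \ref{T:Obstruction} requires.

\begin{corollary}\label{C:General}
Let $Z=X_1\#_YX_2$ be the sum of two odd triples, with $X_1$ and $X_2$ spin. Then $Z$ is not spin. If
\begin{equation}\label{E:Inequality}
3b^+(Z)+4<-\sigma(Z),
\end{equation}
then $Z$ admits no metric of non-negative scalar curvature.
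\end{corollary}

\begin{proof}
By (\ref{E:Invariants}) we have $\sigma(Z)\equiv2\bmod8$, so $w_2(Z)\neq0$. This class vanishes on $W_1$ and $W_2$, hence $w_2(Z)=\delta$. For any metric $g$, Theorem \ref{T:Existence} gives
\[
\kappa_g(w)+\kappa_g(w+w_2(Z))\leq\frac{3b^+(Z)+4}{4}<-\frac{\sigma(Z)}{4}.
\]
Since $b^+(Z)\geq6$, the result follows from Theorem \ref{T:Obstruction}.
\end{proof}

\subsection{Elliptic surfaces}

Let $n\geq2$ be even. Take a curve $C$ of genus $n-1$ with an involution whose quotient is $\CP^1$, and let $T^2$ be an elliptic curve with the involution $-1$. The orbifold $(C\times T^2)/\Z_2$ has $8n$ singular points modelled on $\C^2/\pm1$. Its minimal resolution is $E(n)$. This manifold is simply connected and spin, with $b^+=2n-1$ and $\sigma=-8n$.

Let $f$ be the fibre class. The image of $C\times\{0\}$ resolves to a section $\zeta$, which is a sphere of square $-n$. Let $S$ be one of the exceptional spheres that meet $\zeta$. It meets $\zeta$ transversely in one point, so its complement is simply connected. This is the sphere used in Theorem \ref{T:Main}. Let $\ell$ be Poincar\'e dual to $\zeta-nf$.

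\begin{lemma}\label{L:EllipticTriple}
The triple $(E(n),S,\ell)$ is odd.
\end{lemma}

\begin{proof}
We have $b^+\equiv3\bmod4$, $\ell\cdot S=1$, $\ell\cdot f=1$ and $\ell^2=-3n=-\frac32(1+b^+)$. Friedman \cite[Part III]{Friedman} proved that, on a simply connected elliptic surface, the degree zero Donaldson invariant is $\pm1$ for any bundle whose Stiefel-Whitney class has odd pairing with the fibre. So $q(E(n),\ell)=\pm1$. This value can also be read off from the Donaldson series $e^{Q/2}\sinh^{n-2}(f)$ of $E(n)$, where $Q$ is the intersection form \cite{FSrat}. For $n=2$ it is also calculated in \cite{Kronheimer}.
\end{proof}

\begin{lemma}\label{L:SmallCurvature}
For every $\varepsilon>0$, the manifold $Z=E(m)\#_{\RP^3}E(n)$ has a metric with $\int_Zs^2<\varepsilon$.
\end{lemma}

\begin{proof}
We follow \cite{LeBrun}. Give $C$ an invariant metric that is flat near the fixed points, and give $T^2$ a flat metric of small area. The scalar curvature of the product does not depend on this area. Hence we can arrange that $\int s^2<\varepsilon/4$ on each of the two orbifolds $(C\times T^2)/\Z_2$. Fix these metrics. They are flat near every singular point.

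At all singular points other than the two chosen ones, insert an Eguchi-Hanson metric with scale parameter $\eta$. Join the two chosen points by the metric
\[
\Big(1+\frac{\eta^2}{|x|^2}\Big)^2|dx|^2\qquad\text{on }(\R^4\setminus\{0\})/\pm1 .
\]
This metric has two asymptotically flat ends, which are exchanged by the isometry $x\mapsto\eta^2x/|x|^2$. Both models are scalar flat. On a fixed annulus, they converge to the flat metric in $C^2$ as $\eta\to0$. Interpolating on such annuli changes $\int s^2$ by an amount that tends to zero with $\eta$. The resulting manifold is $Z$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T:Main}]
By Lemma \ref{L:EllipticTriple}, $Z$ is the sum of two odd triples with spin summands. It is simply connected, and it is non-spin by Corollary \ref{C:General}. Write $r=m+n$. Then
\[
b^+(Z)=2r-2,\qquad\sigma(Z)=2-8r,\qquad\chi(Z)=12r-4 .
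\]
The homeomorphism type follows from Freedman's theorem \cite{Freedman}. Since $3b^+(Z)+4=6r-2<8r-2$, inequality (\ref{E:Inequality}) holds. This proves (2).

For (3), recall that the Yamabe invariant is positive only if there is a metric of positive scalar curvature. So it is at most zero by (2). By H\"older's inequality, the Yamabe constant of any metric is at least $-\|s\|_{L^2}$. Lemma \ref{L:SmallCurvature} now shows that the Yamabe invariant is zero.

To prove (1), fix an orientation of $Z$ and a \spinc structure with first Chern class $c$. The Seiberg-Witten moduli space has expected dimension $\frac14(c^2-2\chi-3\sigma)$. For both orientations $b^+>0$. If the expected dimension is negative, then there are no solutions for a generic perturbation.

Suppose instead that $c^2\geq2\chi+3\sigma$. We claim that $c^2>0$. For the original orientation, $2\chi+3\sigma=-2$ and $c^2\equiv\sigma\equiv2\bmod8$, so $c^2\geq2$. For the opposite orientation, $2\chi+3\sigma=48r-14>0$. This proves the claim. Any metric for which the unperturbed equations have a solution satisfies
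\[
\int_Zs^2\geq32\pi^2(c^+)^2\geq32\pi^2c^2,
\]
where $c^+$ is the self-dual part of the harmonic representative \cite{Witten,LeBrun}. By Lemma \ref{L:SmallCurvature}, there is a metric with no solutions.

In both cases, some monopole map has no zeroes. Its finite dimensional approximations then miss the origin, so they contract equivariantly to the basepoint at infinity. Hence the Bauer-Furuta class is zero.
\end{proof}

\begin{remark}
The non-vanishing of the Seiberg-Witten invariant is inherited by blow-ups. Our argument does not have this property, because one of the two classes in (\ref{E:Obstruction}) must be non-zero on each exceptional sphere. We do not know whether $Z\#\overline{\CP}{}^2$ admits positive scalar curvature.
\end{remark}

\end{document}
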